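# Double scaling limits of the two-matrix model and minimal $(p,q)$ models: the general case

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all coprime $p>q\ge2$ we construct a convergent two-matrix integral with polynomial potentials whose double scaling limit is the $(p,q)$ minimal model. The partition function converges to an entire tau function of the string equation $[Q,P]=1$, and the biorthogonal polynomial converges to its Baker–Akhiezer function. The limit has explicit Stokes data and a complete asymptotic expansion around the Chebyshev spectral curve.

## 1 Introduction

Let $V,W$ be polynomials, and let $\kappa$ be a linear combination of products of contours ending in the valleys of $V$ and $W$. The two-matrix model is defined by
$$\langle f,g\rangle=\iint_\kappa f(x)g(y)\,e^{-N(V(x)+W(y)-xy)}dx\,dy,\qquad Z_N=\det\big(\langle x^j,y^l\rangle\big)_{0\le j,l<N}.$$
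When $Z_N\ne0$, we write $\pi_N$ for the monic polynomial of degree $N$ orthogonal to $1,y,\dots,y^{N-1}$.

Douglas [Do] and Daul, Kazakov and Kostov [DKK] predicted that every $(p,q)$ minimal model coupled to gravity is a double scaling limit of such an integral. The limit should be governed by differential operators $P,Q$ of orders $p,q$ with $[Q,P]=1$.

Order by order in $1/N$, the link between scaling limits and minimal models was proved for $q\le2$ by Bergère and Eynard [BE] and by Cafasso and Marchal. Marchal's thesis [Ma], which contains the latter result, asks for the extension to all $(p,q)$ through the two-matrix model. The formal side was settled in [BBE].

Much less is known for actual integrals. The case $q=2$ is a one-matrix problem [FIK, DK1, CIK]. Steepest descent analyses of the two-matrix model treat quartic $W$ [DK2, DG]. To our knowledge, the only minimal model with $q>2$ reached so far is the Ising point $(4,3)$, by Duits, Hayford and Lee [DHL, Ha]. Stokes data of general string equations are discussed in the physics literature [Mo, CIY].

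In this article we obtain all $(p,q)$. Throughout, $p>q\ge2$ are coprime, $n=p+q$, $t=(t_1,\dots,t_{n-1})$, and
$$W(y)=-\sum_{k=1}^q y^k/k .$$

**Theorem 1.1.** There exist a polynomial $V$, polynomials $U_1,\dots,U_{n-1}$ of lower degree, a cycle $\kappa$ and a constant $\lambda\neq0$, all independent of $N$, with the following properties. Put $\varepsilon=\lambda^{-1}N^{-1/n}$ and consider the model with first potential
$$V_t=V+\frac1N\sum_{k=1}^{n-1}t_k\,\varepsilon^{-k}U_k .$$

(a) There are polynomials $b_N(t)$ of degree at most two such that $e^{-b_N(t)}Z_N(t)\to\tau(t)$ locally uniformly on $\mathbb C^{n-1}$. The limit $\tau\not\equiv0$ is the entire tau function of Section 3.

(b) Outside an analytic hypersurface $\mathcal D$ we have $\tau(t)\ne0$, and locally uniformly
$$\sqrt q\;\varepsilon^{(q-1)/2}\,\big(\pi_Ne^{-NV_t}\big)(\varepsilon^q\xi)\longrightarrow\psi(\xi;t)\not\equiv0 .$$

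(c) There are differential operators in $t_1$, $Q=\partial^q+q(\partial^2\log\tau)\partial^{q-2}+\cdots$ and $P=-\frac nq\partial^p+\cdots$, with
$$Q\psi=\xi\psi,\qquad P\psi=\partial_\xi\psi,\qquad [Q,P]=1 .$$

The second theorem identifies the perturbation theory of the limit. Consider curves $x(Z)=Z^q+O(Z^{q-2})$, $y(Z)=\frac nqZ^p+\cdots$, with $x$ and $y$ polynomial. Define $S$ and the times $s_k$ by
$$dS=-y\,dx,\qquad S=-\zeta^n+\sum_{k=1}^{n-1}s_k\zeta^k+O(1/\zeta),\qquad \zeta=x^{1/q}.$$
Let $s^\circ$ be the times of the Chebyshev curve $x=2T_q(Z/2)$, $y=\frac{2n}qT_p(Z/2)$.

**Theorem 1.2.** Let $s$ be near $s^\circ$, let $\hbar>0$ be small, and put $t_k=\hbar^{(k-n)/n}s_k$. Then $t\notin\mathcal D$, and $\hbar^2d_s\log\tau$ has a complete asymptotic expansion in powers of $\hbar$. So do the coefficients of $\hbar^{q/n}Q$ and $\hbar^{p/n}P$, written as operators in $\hbar\partial_{s_1}$. Their leading symbols are $x(Z)$ and $-y(Z)$.

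These expansions form a formal solution of the string equation, of the kind that [BBE] compute by topological recursion. Thus $\tau$ is a non-perturbative completion of the $(p,q)$ model.

The potential $V$ is complex, has large degree, and is obtained by polynomial approximation. We make no claim about the potentials of minimal degree proposed in [DKK].

### Method

There is in general no positivity to guide a steepest descent analysis, so we proceed backwards. We start from the Stokes rays of the string equation and deform them into those of an exactly solvable model with linear potential. We then build a potential for which all the required inequalities hold.

Several tools are borrowed. New Stokes lines are born at crossings as in [BNR, GMN]. Lemma 2.2 is an argument with subdominant solutions in the style of [Si]. We use $\bar\partial$-problems as in [MM], and the proof of Proposition 3.1 adapts an idea of [SW].

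### Outline of the article

- Section 2 introduces Stokes tilings.
- Section 3 constructs $\tau$ and proves Theorem 1.2.
- Section 4 describes the critical potential.
- Section 5 proves Theorem 1.1.
- The appendices contain the construction of the potential.

We write $[x^{-1}]$ for the coefficient of $x^{-1}$ at infinity, and $\mathcal Cf(x)=\frac1\pi\int\frac{f(x')}{x-x'}d^2x'$.

## 2 Stokes tilings

### 2.1 Definitions

Let $x(z)$ be rational of degree $q$, let $S$ be rational up to a logarithm with $e^S$ single valued, and let $\varrho^2$ be rational. Label the preimages $z_1,\dots,z_q$ of $x$, choose branches of $\varrho$, and set
$$M=\big(z_j^m\varrho(z_j)\big)_{0\le m<q,\ 1\le j\le q},\qquad S=\operatorname{diag}(S_j),\quad S_j=S(z_j).$$
In all our examples $\det M$ is a nonzero constant.

A *frame* is a locally constant invertible matrix $C$. When a relabelling replaces $M$ by $M\Pi$, the frame becomes $\Pi^{-1}C$, so that $Me^{NS}C$ is unchanged. The columns $e_j$ of $C^{-1}$ form a basis attached to the sheets.

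Compactify the $x$-plane by replacing each branch value, and $\infty$, by a circle of directions. Write $j\prec l$ at a point if $\operatorname{Re}S_j<\operatorname{Re}S_l$ at all nearby ordinary points.

**Definition 2.1.** A *tiling* is a finite cover by closed sets $F_a$ carrying frames $C_a$, such that on $F_a\cap F_b$ the transition $T=C_aC_b^{-1}$ has unit diagonal and
$$T_{jl}\ne0,\ j\neq l\ \Longrightarrow\ j\prec l .$$
We say that such an entry *uses* the points $z_j$ and $z_l$.

Equivalently, $e_l$ changes only by vectors attached to lower sheets. On the added circles, $j\prec l$ forces the leading Puiseux term of $\operatorname{Re}(S_l-S_j)$ to be positive. All inequalities are therefore strict on compact sets. We may enlarge or subdivide tiles, and perturb $S$ by terms small compared with these leading terms.

Take a partition of unity $\chi_a$ subordinate to slightly enlarged tiles, depending only on the angle near the added circles. The matrix $C=\sum\chi_aC_a$ is a unipotent multiple of each frame present, so it is invertible. For $\Phi=Me^{NS}C$ we have
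$$A:=\bar\partial\Phi\,\Phi^{-1}=M\,e^{NS}\,(\bar\partial C\,C^{-1})\,e^{-NS}M^{-1}.\tag{2.1}$$
The middle factor has entries only where $j\prec l$. Hence $A$ is exponentially small away from the branch values.

### 2.2 Rigidity

**Lemma 2.2.** Consider the cover $x=\eta^r$ of a circle, with exponent $c\eta^{r+1}$, $c\neq0$. Given two tilings of the circle, one can multiply all frames of the first on the right by a constant matrix so that their union is a tiling.

*Proof.* The function $\operatorname{Re}(c\eta^{r+1})$ has $r+1$ minima. At the $k$-th one the corresponding sheet is the lowest, so its vector $v_k$ does not depend on the tile.

For $\omega^r=1$, $\omega\ne1$, we have $|\arg(1-\omega)|<\pi/2$. So, as a sheet $j$ moves from a minimum to an adjacent maximum, it passes every other sheet exactly once. Along this arc, in every tile, $v_k$ therefore equals $e_j$ plus vectors of lower sheets.

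Assigning to each sheet the vector of a nearest minimum thus gives frames compatible with the tiling. At a maximum, this shows that $v_{k+1}$ is $\pm v_k$ plus a combination of the other $r-1$ vectors. The sign depends only on the branches of $\varrho$. The unique linear relation among the $v_k$ is therefore the same for both tilings, and $v_k\mapsto v_k'$ gives the required matrix. $\square$

Suppose that at a simple branch point the two colliding values of $S$ differ by a term of exact order $(x-x_*)^{3/2}$, and that nearby transitions use only these two sheets. By Lemma 2.2 with $r=2$, the tiling is that of the Airy functions. The usual Airy parametrix [DKMVZ] then gives a holomorphic invertible matrix on a fixed disc, equal to $(I+O(1/N))\Phi$ on a surrounding annulus, with a full expansion in $1/N$.

We always replace $\Phi$ by this parametrix inside the disc and interpolate on the annulus. Then $A=0$ in the disc, and $A=O(1/N)$ with all derivatives on the annulus. The construction applies blockwise when several disjoint pairs collide. It is stable under small perturbations that keep $dS=0$ at the branch points.

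### 2.3 Walls

Take $x=\zeta^q$ and $\varrho=\zeta^{-(q-1)/2}$, and describe points of the cover by $\theta=q\arg\zeta$. Label the sheets by increasing $\theta$ in a window of length $2\pi q$. One turn around $0$ replaces $M$ by $M\Sigma$, where $\Sigma_{j+1,j}=1$, $\Sigma_{1q}=(-1)^{q-1}$, and the other entries vanish.

We consider $3(q-1)$ *walls*, grouped in triples. Wall $\nu$ belongs to triple $\mu(\nu)=\lceil\nu/3\rceil$ and has a position $\theta_\nu$. It lies over the direction $\theta_\nu \bmod 2\pi$, and its *partners* are the sheets $\theta_\nu+2\pi j$, $1\le j\le q-\mu(\nu)$.

The matrix $T_\nu$ of a wall is the frame before it times the inverse of the frame after it, going counterclockwise. It belongs to a group $G_\nu$:

- for the two outer walls of a triple, $G_\nu$ consists of the matrices $I+\sum_jc_jE_{\theta_\nu,\theta_\nu+2\pi j}$;
- for the middle wall, $G_\nu$ consists of their transposes.

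The *elementary* choice keeps only the offset $j=q-\mu$, with coefficients $(-1)^j,\,-(-1)^j,\,(-1)^j$ along the triple.

Let $\mathcal P$ be the convex set of increasing sequences with
$$\theta_{\nu'}-\theta_\nu<2\pi\big(\mu(\nu')-\mu(\nu)+1\big)\qquad(\nu<\nu').$$
All walls and partners then lie in $[\theta_1,\theta_1+2\pi q)$. Let $\mathcal P_0\subset\mathcal P$ be the convex subset where $\theta_{\nu'}-\theta_\nu<2\pi$ whenever $\mu(\nu')-\mu(\nu)\le1$.

**Lemma 2.3.** There are matrices $T_\nu(\theta)\in G_\nu$, for $\theta\in\mathcal P$, that are elementary on $\mathcal P_0$ and have the following property. Along any path in $\mathcal P$ in general position, they are the transitions between single-valued frames on the cylinder cut by the walls. The matrix $T_\nu$ changes only when a wall $\nu'>\nu$ crosses it, and then by conjugation with $T_{\nu'}^{\pm1}$.

*Proof.* Suppose all $\theta_\nu\in(0,\pi)$. An elementary triple multiplies to a signed transposition of the sheets $1$ and $1+q-\mu$. The ordered product of these transpositions is $\Sigma$, and no other choice of signs gives $\Sigma$. So the frames close up. In $\mathcal P_0$ no two walls ever share a sheet, so nothing changes there.

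If a wall $\nu'>\nu$ crosses wall $\nu$, then $\theta_{\nu'}=\theta_\nu+2\pi j_0$ with $1\le j_0\le\mu(\nu')-\mu(\nu)$. All sheets of $\nu'$ are then partners of $\nu$, so $G_{\nu'}$ normalises $G_\nu$. Conjugating $T_\nu$ preserves the product at the crossing.

The result does not depend on the path. Indeed, by downward induction the walls after $\nu$ define a flat connection, and $T_\nu$ is parallel for it over the contractible set $\mathcal P$. $\square$

## 3 The $(p,q)$ string equation

### 3.1 Stokes data

Put $\alpha_0=n/q>2$ and $\xi=\zeta^q$, and let $M_0=(\zeta_j^{m-(q-1)/2})$. Set
$$\Theta=-\zeta^n+\sum_{k=1}^{n-1}t_k\zeta^k .$$
Fix $\varphi_0$ slightly larger than $\pi/\alpha_0$. For $1\le j<q$, let $\sigma_j$ be the sign of $\sin\pi j\alpha_0$, which is nonzero by coprimality.

The *standard tiling* has elementary walls. The triple with offset $j$ sits at $\theta=\varphi-\pi j$, where
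$$\varphi\in\sigma_j\Big\{-\varphi_0,\ -\frac{\pi}{2\alpha_0},\ \frac{\pi}{2\alpha_0}\Big\}.$$
Since $|\varphi|<\pi/2$, these positions lie in $\mathcal P_0$. On $|\zeta|=1$, the value of $\operatorname{Re}(-\zeta^n)$ at $\varphi+\pi j$ minus its value at $\varphi-\pi j$ is $2\sin(\pi j\alpha_0)\sin(\alpha_0\varphi)$. Its signs along each triple are $+,-,+$, as Definition 2.1 requires.

We look for an entire invertible matrix $\Psi(\xi;t)$ such that, in each sector $a$ at infinity,
$$\Psi=\big(I+O(1/\xi)\big)M_0\,e^{\Theta}C_a .\tag{3.1}$$

### 3.2 Existence and Lax pair

Put $\Phi=M_0e^\Theta C$ for $|\xi|\ge1$. Extend it to the unit disc as a smooth invertible matrix, holomorphic in $t$. To do so, first deform $\Theta$ to $0$ with a radial cutoff, then contract the loop $M_0C$, which has constant determinant.

The matrix $A=\bar\partial\Phi\,\Phi^{-1}$ is a Schwartz function. The product $\Psi=R\Phi$ solves (3.1) when
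$$R+\mathcal C(RA)=I .\tag{3.2}$$
In that case $\det R=\exp(-\mathcal C\operatorname{tr}A)\ne0$. The operator $K_t:r\mapsto\mathcal C(rA)$ is compact on bounded continuous rows, and holomorphic in $t$. Let $\mathcal D$ be the analytic set where $1+K_t$ is not invertible.

**Proposition 3.1.** The set $\mathcal D$ contains no line in the direction $t_1$. Outside $\mathcal D$, the first row $\boldsymbol\psi$ of $\Psi$ satisfies $Q\boldsymbol\psi=\xi\boldsymbol\psi$ and $P\boldsymbol\psi=\partial_\xi\boldsymbol\psi$, where $Q,P$ have orders $q,p$ and $[Q,P]=1$.

*Proof.* Consider entire rows $r\Phi$ with $r$ of polynomial growth. Since $\bar\partial r$ decays rapidly, $r$ has an asymptotic Laurent expansion at infinity. In each frame, the components of $r\Phi$ are therefore asymptotic to
$$\zeta_j^{-(q-1)/2}f(\zeta_j)\,e^{\Theta(\zeta_j)},$$
with a single formal Laurent series $f$. Call $\deg f$ the order of the row.

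The kernel of $1+K_t$ consists of the rows of negative order. A nonzero row has $f\neq0$, for otherwise its multiples by powers of $\xi$ would give an infinite-dimensional kernel. The derivative $\partial=\partial_{t_1}$ raises the order by exactly one.

Suppose the kernel were nontrivial along a whole line. Choose a local holomorphic section $\phi$, of order $o<0$. The determinant of $\phi,\partial\phi,\dots,\partial^{q-1}\phi$, divided by $e^{\operatorname{tr}\Theta}$, is entire. It is asymptotic to a nonzero multiple of $\xi^{o}$, which is impossible.

Outside $\mathcal D$, the row $\boldsymbol\psi$ has $f=1+w_1/\zeta+\cdots$, and rows of negative order vanish. Hence every row of order $k$ is obtained from $\boldsymbol\psi$ by a differential operator of order $k$. Apply this to $\xi\boldsymbol\psi$ and $\partial_\xi\boldsymbol\psi$. We get
$$Q=\partial^q-q(\partial w_1)\partial^{q-2}+\cdots,\qquad P=-\tfrac nq\partial^p+\cdots .$$
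Differentiating $Q\boldsymbol\psi=\xi\boldsymbol\psi$ in $\xi$ gives $[Q,P]=1$. $\square$

Let $\Lambda=M_0\operatorname{diag}(\zeta_j)M_0^{-1}$, the companion matrix of $\zeta^q-\xi$. The Jimbo–Miwa–Ueno form [JMU] is
$$\omega=\sum_k\omega_k\,dt_k,\qquad \omega_k=[\xi^{-1}]\operatorname{tr}\big(R^{-1}\partial_\xi R\,\Lambda^k\big).$$
We define $\tau$, up to a constant factor, by $d\log\tau=\omega$. Section 5.3 shows that $\omega$ is closed and that $\tau$ is entire. Directly from the definition, $\omega_1=-w_1$. This gives the form of $Q$ stated in Theorem 1.1.

### 3.3 Proof of Theorem 1.2

**The times are local coordinates.** There are $n-1$ parameters on each side. Suppose a variation of the curve has $\delta s=0$. Then the polynomial $\delta S+y\,\delta x$ in $Z$ is $O(1/\zeta)$, hence zero. Differentiating gives $y'\delta x=x'\delta y$. At the Chebyshev curve $x'$ and $y'$ are coprime, and $\deg\delta x\le q-2$. So $\delta x=\delta y=0$.

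**A tiling for the Chebyshev curve.** Write $\alpha=\alpha_0$ and $Z=2\cosh(w/q)$. Then
$$x=2\cosh w,\qquad S=-2\cosh\alpha w+\frac{2\alpha}{\alpha-2}\cosh(\alpha-2)w .$$
The sheets $w\pm i\pi j$ collide at $w=0$, over $x=2(-1)^j$. The half-strip $\operatorname{Re}w\ge0$, $|\operatorname{Im}w|<\pi/2$ covers the half-plane $(-1)^j\operatorname{Re}x>0$. We have
$$\operatorname{Re}\big(S(w+i\pi j)-S(w-i\pi j)\big)=4\sin(\pi j\alpha)\operatorname{Im}F(w),$$
where
$$F=\sinh\alpha w-\frac{\alpha}{\alpha-2}\sinh(\alpha-2)w,\qquad F'=2\alpha\sinh((\alpha-1)w)\sinh w .$$

Since $F'>0$ on the positive axis, $\operatorname{Im}F>0$ just above it. This gives a path from $0$, asymptotic to $\operatorname{Im}w=\pi/2\alpha$, on which $\operatorname{Im}F>0$.

Next, $\operatorname{Im}F<0$ on the segment $(0,i\varphi_0]$, where $F'<0$. It stays negative on the horizontal half-line issued from $i\varphi_0$, because $\sin\alpha\varphi_0<0<\sin(\alpha-2)\varphi_0$.

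These two paths and their conjugates provide three walls from the branch point to the three standard directions of the triple $j$, with the right signs. Walls with different $j$ never interact: they either use disjoint sheets or lie in opposite half-planes.

Take $\varrho=(x'(Z)/q)^{-1/2}$. Give each triple elementary matrices, with the sign that makes the frames close around its branch point. They then close at infinity as well. By the proof of Lemma 2.3, the signs are therefore the standard ones.

**Asymptotics.** Outside small discs around $\pm2$, the tiling remains valid for nearby curves. Take $N=1/\hbar$ and insert the Airy parametrices. Then $A$ is $O(\hbar)$ with a full expansion on two annuli, and is exponentially small elsewhere.

Equation (3.2) for this $A$ is solved by a Neumann series. Its solution $\tilde R=I+O(\hbar)$ has a full expansion and is holomorphic in $s$. Put $\xi=\hbar^{-q/n}x$. After left multiplication by a constant triangular matrix, the resulting entire matrix solves (3.1). Comparing with it, Liouville's theorem shows that $1+K_t$ has trivial kernel, so $t\notin\mathcal D$.

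As formal series at infinity, $RM_0$ is a constant left multiple of $\tilde RMe^{S/\hbar-\Theta}$. This gives the expansion of $\omega$.

Finally, away from the discs, the components of $\boldsymbol\psi$ are constant multiples of $\varrho\,e^{S/\hbar}(1+O(\hbar))$, with full expansions. At fixed $x$ we have $\partial_{s_1}S=Z$ and $\partial_xS=-y$. The equations $Q\boldsymbol\psi=\xi\boldsymbol\psi$ and $P\boldsymbol\psi=\partial_\xi\boldsymbol\psi$, evaluated at sufficiently many points $Z$, determine the coefficients of $Q$ and $P$ through systems that are Vandermonde at leading order. This gives their expansions and symbols. $\square$

## 4 The critical potential

From now on,
$$x(z)=\frac{z^q}{1-z},\qquad u=\frac1{1-z},\qquad z_*=\frac q{q-1},\qquad \varrho=z^{-(q-1)/2}(1-z/z_*)^{-1/2}.$$
The map $x$ is totally ramified at $z=0$. It has a simple branch point at $z_*$, where $u=1-q$ and $x=x_*<0$.

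Over large $x$ there is one *physical* sheet, labelled $1$, with $z\to1$ and $u\sim x$. The other $q-1$ sheets have $z\to\infty$. Over $x>0$, the physical sheet is the preimage in $(0,1)$.

The exactly solvable exponent is
$$S_0=-\log(1-z)+W(z)-x(z)z,\qquad dS_0=-z\,dx .$$

**Proposition 4.1.** There is a polynomial in $u$, of degree $d>n+2$, whose sum $S$ with $S_0$ has a tiling with the following properties.

(i) $S=-(\lambda z)^n+O(z^{n+1})$ for some $\lambda\neq0$. Near $x=0$ the tiling is the standard one in the variable $\lambda^qx$.

(ii) At $z_*$, the hypotheses of the Airy parametrix hold.

(iii) In all tiles that reach infinity, $e_1$ is the same vector $\delta_0$.

The proof is in Appendix B. By (i), the spectral curve $(x,-dS/dx)$ behaves like $(z^q,z^p)$ at $z=0$.

Set $\phi_k=(u-1)^k(u+q-1)^2/q^2$. Then $\phi_k=z^k+O(z^{k+1})$ at $z=0$, and $d\phi_k(z_*)=0$. We define the potentials by expanding on the physical sheet:
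$$S=-V(x)+\log x+O(1/x),\qquad \phi_k=-U_k(x)+O(1/x).$$
The exponent attached to $V_t$ is given by $NS_t=NS+\sum_kt_k\varepsilon^{-k}\phi_k$.

## 5 The double scaling limit

Let $t$ vary in a compact set disjoint from $\mathcal D$.

### 5.1 Convergence of the $\bar\partial$-problem

Let $\Phi_N=Me^{NS_t}C$, modified by the Airy parametrix near $x_*$. Put
$$x=\varepsilon^q\xi,\qquad D=\operatorname{diag}\big(\varepsilon^{m-(q-1)/2}\big)_{0\le m<q}.$$
By (i), $D^{-1}\Phi_N(\varepsilon^q\xi)\to\Phi(\xi)$ smoothly on compact subsets of $|\xi|\ge1$. We replace this matrix by $\Phi$ on $|\xi|\le2$, and interpolate on $2\le|\xi|\le3$. Let $A_N$ be the resulting matrix $\bar\partial\Phi_N\Phi_N^{-1}$, in the variable $\xi$ and conjugated by $D$.

Fix a small $r>0$. Formula (2.1) gives three estimates, which also hold for derivatives.

- On $|x|\le r$, we have $A_N\to A$ locally uniformly in $\xi$, and $|A_N|\le Ce^{-c|\xi|^{n/q}}$. Indeed, the terms in $t$ are $O(|\xi|^{(n-1)/q})$.
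- On the Airy annulus, the matrix is $O(1/N)$ in the variable $x$ and before conjugation. Conjugation by $D$ costs a factor $O(|\varepsilon|^{1-q})$.
- Elsewhere, it is $O(e^{-cN(1+|x|)})$.

The norm $\sup_\xi\int|A(\xi')|\,|\xi-\xi'|^{-1}d^2\xi'$ is invariant under rescaling of the $(0,1)$-form $A\,d\bar\xi$. Moreover $|\varepsilon|^{1-q}/N\to0$. Hence $A_N\to A$ and $\partial A_N\to\partial A$ in this norm.

For large $N$, equation (3.2) with $A_N$ therefore has a solution $R_N$, and $R_N^{\pm1}\to R^{\pm1}$ uniformly. Differentiating (3.2) shows that $\partial R_N\to\partial R$ uniformly as well.

Return to the variable $x$ by setting $\mathcal R_N(x)=DR_N(\xi)D^{-1}$. The matrix $\Psi_N=\mathcal R_N\Phi_N$ is entire and invertible, $\mathcal R_N=I+O(1/x)$ at infinity, and
$$D^{-1}\Psi_N(\varepsilon^q\xi)\longrightarrow\Psi(\xi).\tag{5.1}$$

We also need
$$\mathcal R_N^{\pm1},\ \partial_x\mathcal R_N=O(1)\quad\text{on the Airy annulus}.\tag{5.2}$$
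To see this, split the integral in (3.2). The region $|x|\le r$ contributes $D\,O(\varepsilon^q)\,D^{-1}=O(\varepsilon)$, and this contribution is holomorphic near the annulus. The annulus contributes $O(1/N)$ times the $C^1$ norm of $\mathcal R_N$ there. The rest is exponentially small. This proves (5.2).

### 5.2 Identification with the two-matrix model

For a cycle $\gamma$ joining valleys of $W$, put
$$w_{\gamma,l}(x)=\int_\gamma y^le^{N(xy-W(y))}dy,\qquad 0\le l\le q-2 .$$
We use two results from the literature.

**Riemann–Hilbert problem** [KM; BM, §2]. Let $n_l=\lceil(N-l)/(q-1)\rceil$. Consider a $q\times q$ matrix $Y$ with
$$Y=(I+O(1/x))\operatorname{diag}(x^N,x^{-n_0},\dots,x^{-n_{q-2}}).$$
For each term $\Gamma\times\gamma$ of $\kappa$, its jump on $\Gamma$ is $I+\sum_le^{-NV}w_{\gamma,l}E_{1,l+2}$. Such a $Y$ exists if and only if $Z_N\ne0$, and then $Y_{11}=\pi_N$.

**Variation formula** [BM]. Under a variation $\delta V$,
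$$\delta\log Z_N=-N\,[x^{-1}]\ \delta V\cdot(Y^{-1}Y')_{11}.\tag{5.3}$$

Cut a neighbourhood of infinity into sectors, each carrying one frame $C_a$, by rays $\Gamma$ which we prolong to the origin. By (iii), the transitions there have the form
$$T=\begin{pmatrix}1&c\\0&T'\end{pmatrix}.$$
If $c\ne0$, the ray lies in a valley of $V$.

The blocks $T'$ form a tiling for the $q-1$ unphysical sheets, whose leading exponent is a multiple of $z^q$. The saddle point method for the integrals $w_{\gamma,l}$ gives another such tiling. By Lemma 2.2 with $r=q-1$, we can choose in each sector a basis of cycles $\gamma_j^a$, independent of $N$ and $t$, with two properties.

First, the matrices $\mathcal W_a=(w_{\gamma^a_j,l})_{j,l}$ satisfy $\mathcal W_a=T'\mathcal W_b$. Second, in sector $a$,
$$w_{\gamma_j^a,l}=O\big(z_j^{\,l-(q-2)/2}\,e^{N(xz_j-W(z_j))}\big).$$
Here we have replaced the saddle point by $z_j$, which changes the exponent by $o(1)$.

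In sector $a$, define
$$Y=\Psi_NC_a^{-1}\operatorname{diag}(e^{NV_t},\mathcal W_a).$$
Its jump on a ray $\Gamma$ is the one required above, with $\gamma_\Gamma=\sum_jc_j\gamma_j^b$. The product of the jumps around the origin is the identity, so $\sum_\Gamma\gamma_\Gamma=0$. Hence
$$\kappa=\sum_\Gamma\Gamma\times\gamma_\Gamma$$
is a combination of products of contours joining valleys. It is independent of $N$ and $t$.

The first column of $Y$ is entire and $O(x^N)$. On the unphysical sheets we have
$$M_{mj}=O(z_j^{m-q/2}),\qquad e^{NS_t}e^{N(xz_j-W(z_j))}=O(z_j^{-N}),\qquad |z_j|^{q-1}\asymp|x| .$$
The entry of $Y$ in row $m$ and column $l+2$ is therefore
$$O\big(|x|^{(m+l+1-q-N)/(q-1)}\big).$$
It is a Cauchy transform, so it expands in integer powers of $x$. It is thus $O(x^{-n_l})$, and $O(x^{-n_l-1})$ when $m=0$.

Since $\det Y$ is a nonzero constant, a constant left multiple of $Y$ solves the Riemann–Hilbert problem. Hence $Z_N\ne0$. The row $m=0$ has the decay that characterises $\pi_N$, and $\varrho(1)=\sqrt q$. So, for a suitable sign of $\delta_0$, the first entry of $\Psi_N\delta_0$ is $\sqrt q\,\pi_Ne^{-NV_t}$.

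Together with (5.1), this proves the convergence in (b), with $\psi=\boldsymbol\psi\,\delta_0$. This function is not identically zero, because the rows $\partial^m\boldsymbol\psi$, $m<q$, span those of the invertible matrix $\Psi$. Proposition 3.1 gives (c).

### 5.3 The partition function

As an asymptotic series at infinity,
$$(Y^{-1}Y')_{11}=N(V_t+S_{t,1})'+(M^{-1}M')_{11}+(M^{-1}\mathcal R_N^{-1}\mathcal R_N'M)_{11},$$
where $S_{t,1}$ is the value of $S_t$ on the physical sheet. This series is $O(1/x)$, so in (5.3) we may replace $-U_k$ by $\phi_k$.

The first two terms contribute an affine function of $t$ to $\partial_{t_k}\log Z_N$. The coefficient of $t_l$ in it is $\varepsilon^{-k-l}[x^{-1}]\,\phi_k(\phi_l+U_l)'$. This is symmetric in $k$ and $l$, because $\phi_k\,d\phi_l$ has no residue. The contribution is therefore $\partial_{t_k}b_N$ for a polynomial $b_N$ of degree at most two.

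For an unphysical sheet $j$, Lagrange interpolation gives $(M^{-1})_{jm}=O\big(1/(z_j\varrho(z_j))\big)$. Hence
$$(M^{-1}\mathcal R_N^{-1}\mathcal R_N'M)_{jj}=O(z_j^{q-2}x^{-2})=o(1/x).$$
We may thus add the unphysical sheets to the third term. This gives
$$\partial_{t_k}(\log Z_N-b_N)=[\xi^{-1}]\operatorname{tr}\big(R_N^{-1}\partial R_N\,\Lambda_{k,N}\big),\qquad \Lambda_{k,N}=\varepsilon^{-k}D^{-1}M\phi_kM^{-1}D .$$
The matrix $\Lambda_{k,N}$ is polynomial in $\xi$ and tends to $\Lambda^k$. On $|x|\le r$ it is bounded by a fixed power of $1+|\xi|$.

By Green's formula, the right-hand side equals
$$\frac1\pi\int\operatorname{tr}\Big(\big([A_N,R_N^{-1}\partial R_N]-\partial A_N\big)\Lambda_{k,N}\Big)\,d^2\xi .$$
The part $|x|\le r$ converges to $\omega_k$ by dominated convergence. By (5.2), the Airy annulus contributes $O(|\varepsilon|^{-k}/N)$, which tends to zero since $k<n$. The rest is exponentially small.

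Thus $d(\log Z_N-b_N)\to\omega$ locally uniformly outside $\mathcal D$. Adjust the constant term of $b_N$ at one point. The entire functions $e^{-b_N}Z_N$ then converge on the connected set $\mathbb C^{n-1}\setminus\mathcal D$ to a nonvanishing function $\tau$ with $d\log\tau=\omega$.

Since $\mathcal D$ contains no $t_1$-line, Cauchy's formula in $t_1$ extends the convergence across $\mathcal D$. This proves (a) and completes the proof of Theorem 1.1. $\square$

## 6 Conclusion and outlooks

Every $(p,q)$ minimal model is the double scaling limit of a convergent two-matrix integral, with the same explicit rule for the Stokes data in all cases. The limit is stable: the proof applies, with the same $\kappa$ and $\tau$, to all nearby exponents of the same degree that keep the vanishing conditions at $z=0$ and $z_*$.

Two questions remain. The first is whether the potentials of minimal degree of [DKK] admit a suitable cycle. The second is which other solutions of the string equation can be reached by varying $\kappa$.

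## Appendix A: Deforming the Stokes rays

Put $\alpha_1=(q+1)/q$. For $\operatorname{Re}\alpha>1$, consider the exponent $-e^{i\alpha\theta}$ on the $\theta$-line. An entry with offset $j$ of a wall at $\theta$ is *valid* if
$$\operatorname{Re}\big(e^{i\alpha\theta}(1-e^{2\pi ij\alpha})\big)$$
is positive for an outer wall, and negative for a middle wall.

**Lemma A.1.** There is a continuous path $(\alpha(s),\theta(s))$, $s\in[-1,1]$, with $\operatorname{Re}\alpha>1$ and $\theta\in\mathcal P$, along which all nonzero entries of all $T_\nu$ are valid. It starts at $\alpha_0$ with the standard positions. It ends at $\alpha_1$ with
$$\theta_\nu=k_\nu\pi/\alpha_1+\nu\eta,\qquad (k_\nu)=(0,1,2,\ 2,3,4,\ 4,5,6,\dots),$$
where $\eta>0$ is small.

*Proof.* We keep $e^{2\pi ij\alpha}\ne1$ for $1\le j<q$. Each entry is then valid on alternate open intervals of length $\pi/\operatorname{Re}\alpha$.

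Call a wall *left anchored*, with label $k$, if $\theta=k\pi/\operatorname{Re}\alpha$, with $k$ even for an outer wall and odd for a middle wall. If $\operatorname{Im}\alpha\ge0$, all entries of a left anchored wall are valid, since $|e^{2\pi ij\alpha}|\le1$. Symmetrically, if $\operatorname{Im}\alpha\le0$, an elementary wall is valid when its partner is at a multiple of $\pi/\operatorname{Re}\alpha$ of the opposite parity. We then call it *right anchored*. Coinciding neighbours are separated by the small displacement $\nu\eta$.

*Step 1.* At $\alpha=\alpha_0$, move each wall linearly to the left anchored position in its interval. It moves by less than $\pi/\alpha_0<\pi/2$. The order is preserved, and we stay in $\mathcal P$.

A new entry may appear at a crossing. It is valid at that moment, by transitivity of $\prec$, and it is valid at the final position. These two positions are less than $\pi/\alpha_0$ apart, so it is valid in between.

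*Step 2.* Let $B$ be a large integer plus $1/2q$. Move $\alpha$ to $B$ through the upper half-plane, increasing $\operatorname{Re}\alpha$ and keeping the walls left anchored. The positions contract, so they stay in $\mathcal P$ and end in $\mathcal P_0$. By Lemma 2.3, the matrices are elementary again.

*Step 3.* At $\alpha=B$, shift triple $\mu$ by $\pi\mu/(qB)$. Since $\arg(1-e^{2\pi ijB})=-\pi/2+\pi j/2q$, each wall stays in its interval and becomes right anchored. The order is preserved.

Now move $\alpha$ to $2B$ through the lower half-plane, with $\operatorname{Re}\alpha$ increasing and the walls right anchored. The distance between consecutive triples becomes $2\pi(1-B/\operatorname{Re}\alpha)+O(1/B)$. We stay in $\mathcal P_0$, and at the end this distance is $\pi+O(1/B)$.

*Step 4.* Place each wall at the centre of its interval, and let it follow that centre. Let $\alpha$ make a loop around $\lfloor2B\rfloor+1/b$, for some $1\le b<q$, enclosing no other point where some $e^{2\pi ij\alpha}=1$. This changes $\arg(1-e^{2\pi ij\alpha})$ by $\pm2\pi$ exactly when $b\mid j$. It therefore shifts the labels of these triples by $\mp2$.

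The divisibility matrix is unitriangular. So a sequence of such loops changes the labels of the triples by arbitrary even integers, and we can reach the labels $(k_\nu)$ of the statement. The loops needed do not depend on the integer part of $B$. All displacements are thus $O(1/B)$, and we stay in $\mathcal P_0$ for large $B$.

*Step 5.* Reverse Step 3 with the new labels. Then move $\alpha$ from $B$ to $\alpha_1$ through the upper half-plane, with the walls left anchored. We stay in $\mathcal P$, because $k_{\nu'}-k_\nu\le2(\mu(\nu')-\mu(\nu)+1)$ and $\operatorname{Re}\alpha>1$. $\square$

## Appendix B: Proof of Proposition 4.1

### Step 1: a tiling for $S_0$

Let $f_x(z)=-\log(1-z)+W(z)-xz$. Then $f_x'=x(z)-x$, so the saddle points are the $z_j$, with critical values $S_0(z_j)$. Let $H$ be the $q$-dimensional homology of contours in $\mathbb C\setminus\{1\}$ whose ends lie in the sectors where $\operatorname{Re}W\to-\infty$.

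Through each saddle, steepest descent gives a contour on which $\operatorname{Re}f_x$ has a strict maximum at that saddle. For nearby $x$, the classes $e_j\in H$ of these contours satisfy
$$\int_{e_j}\frac{z^m}{1-z}\,e^{Nf_x}dz=cN^{-1/2}\big(M_{mj}+o(1)\big)e^{NS_0(z_j)}\qquad(N\to\infty).$$
They therefore form a basis. Comparing two such bases as $N\to\infty$ gives the condition of Definition 2.1.

The same construction works in a small sector at each point of the added circles.

- At $x=0$, rescale $z$ by $|x|^{1/q}$ and choose contours for $z^{q+1}/(q+1)-xz$. Prolong them by fixed descending paths of $f_0$.
- At $x_*$, do the same with the local cubic, keeping fixed contours for the other sheets. The transitions then use only the colliding pair.
- At infinity, rescale by $|x|^{1/(q-1)}$ for the unphysical saddles, and choose contours avoiding the origin. For the physical saddle, take a small circle $\delta_0$ around $z=1$.

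We also have $e_1=\delta_0$ over $x>0$. Indeed, $\operatorname{Im}f_x=0$ along the descending path that leaves $z_1\in(0,1)$ upwards. This path cannot reach the boundary of the sector $0<\arg z<\pi/q$:

- on $[0,1)$, the function $f_x$ is minimal at $z_1$;
- on $(1,\infty)$, we have $\operatorname{Im}f_x=\pi$;
- on $\arg z=\pi/q$, we have $\operatorname{Im}f_x<0$.

So the path ends in the valley around the positive axis. Together with its conjugate, it encircles $z=1$ once.

By compactness we obtain a tiling for $S_0$ in which $e_1=\delta_0$ on every tile meeting the positive axis or infinity.

### Step 2: an exponent on a slit plane

Take the path of Lemma A.1 to be constant near its ends, with the walls in general position. Approximate $\alpha(s)$ by a polynomial with the same end values, so closely that all entries stay valid. For large $L$, define $w(h)$ by
$$w'(h)=1/\alpha\big(\tanh(h/L)\big),\qquad w(h)-h/\alpha_1\to0\quad(h\to+\infty).$$
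Since $\operatorname{Re}w'>0$, the map $w$ is injective on a strip of width proportional to $L$. Its inverse satisfies
$$h\big(w(h_0)+i\theta\big)=h_0+i\,\alpha(\tanh(h_0/L))\,\theta+o(1)\qquad(L\to\infty),$$
uniformly for real $h_0$ and bounded $\theta$.

Put $\zeta=e^{w/q}$ and $g(\zeta)=e^{h}\zeta^{-q-1}$. Slit the $\zeta$-plane along the curve $w(h_0)+i(\theta_1-\eta)$. The function $g$ is holomorphic and nonvanishing on the slit plane, and continues a fixed angle beyond each side of the slit. Moreover,
$$g\to1\ \ (\zeta\to\infty),\qquad \zeta^{1-p}g\to c\neq0\ \ (\zeta\to0),\qquad \zeta g'/g=O(1).$$

Consider the walls $x=\exp\big(w(h_0)+i\theta_\nu(\tanh(h_0/L))\big)$. For large $L$, Lemmas 2.3 and A.1 show that they define a tiling for $-\zeta^{q+1}g(\zeta)$. It has four properties.

- Its inequalities survive a small relative error in the exponent.
- No transition uses a point of the slit, since all walls and partners lie in $[\theta_1,\theta_1+2\pi q)$.
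- Near $0$ it is the standard tiling, up to a rotation.
- Near infinity it tends to a tiling of the circle for $-\zeta^{q+1}$. The slit is asymptotic to the positive axis and lies inside one tile.

### Step 3: gluing

Let $v=u-1$, so that $\zeta=x^{1/q}=v(1+O(v))$. Let $\sigma$ be the Taylor polynomial of degree $n$ of $S_0$ in $v$. It begins with $-\frac q{q+1}v^{q+1}$. For small $\delta>0$, put
$$\tilde S=S_0-\sigma+\sigma\,g(v/\delta).$$
This function is holomorphic off an arc $\ell$ joining $u=1$ to $u=\infty$. The arc first follows the rescaled slit, and then the real axis $u>1$.

Near $v=0$, uniformly in $\delta$,
$$\tilde S=-\tfrac q{q+1}\,\zeta^{q+1}g(\zeta/\delta)\,\big(1+O(\zeta)\big).$$
On compact sets of the $u$-plane away from $u=1$, we have $\tilde S\to S_0$ as $\delta\to0$.

Use the rescaled tiling of Step 2 on $|x|\le r$, and the tiling of Step 1 on $|x|\ge r$. By Lemma 2.2, their limiting tilings of the circle are compatible after a constant change of basis. Choose $r$ small, and then $\delta$ small. We obtain a tiling valid for $\tilde S$ on any fixed disc $|u|\le\rho$.

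The inner frame on $\ell$ near $|x|=r$ also has $e_1=\delta_0$, because the physical sheet is the lowest there.

### Step 4: freeing the outer part of $\ell$

Along the outer part of $\ell$, transitions may still use the physical sheet. They do so only through entries $T_{1l}$, since $e_1=\delta_0$ there.

Take $\rho$ large, and describe points by the physical value of $u$. After enlarging and subdividing tiles, we may assume two things.

- In $|u|\ge\rho$, the tiles are separated by rays with nonzero arguments in $2\pi\mathbb Q$.
- A thin sector $\{|u|\ge u_0,\ |\arg u|\le\varphi_*\}$ is cut by circles $|u|=u_k<\rho$ into tiles with frames $C_0,\dots,C_m$, where $C_0$ is the inner frame.

Let $H_k$ be the span of $e_2,\dots,e_q$ in the frame $C_k$. Choose $0=\vartheta_0<\vartheta_1<\dots<\vartheta_m<\varphi_*$ in $2\pi\mathbb Q$.

At a point of the sector, let $k$ be the largest index with $|u|\ge u_k$ and $|\arg u|\ge\vartheta_k$. Modify the frame at that point by adding multiples of $\delta_0$ to $e_2,\dots,e_q$, so that they lie in $H_k$.

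Inside the sector, transitions now use the physical sheet only along $2m$ disjoint L-shaped arcs. Each arc runs from the boundary of the sector along $|u|=u_k$ to the argument $\pm\vartheta_k$, and then radially to infinity. These arcs avoid $\ell$. All required inequalities still hold, except possibly those of the form $1\prec l$ on the radial parts.

### Step 5: polynomial approximation

Remove from the disc $|u|\le\rho$ a connected open neighbourhood of $\ell\setminus\{1\}$. Choose it to contain the open sector, but no used point outside the sector, and to stay away from $u=1-q$. Then add back the parts of the L-shaped arcs that lie in the disc. The resulting compact set $K$ has connected complement.

On each L-shaped arc, subtract from $\tilde S$ a continuous nonnegative function that vanishes at the point of attachment and is large from the corner on. Lowering $\operatorname{Re}S_1$ preserves the inequalities $1\prec l$. So all required inequalities now hold on $K$.

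The function $(\tilde S-S_0+\sigma)/v^n$ is continuous on $K$, holomorphic in its interior, and nonzero at $v=0$. By Mergelyan's theorem, it is a uniform limit of polynomials $\tilde h$ on $K$. Put
$$\hat S=S_0-\sigma+v^n(\tilde h+c'),$$
where the constant $c'$ is chosen so that $d\hat S(z_*)=0$. This constant is small when $\delta$ and the approximation error are small.

The inequalities persist on $K$. Near $v=0$, the error is small relative to $|v|^n$. Near $z_*$, the function $\hat S-S_0$ is small and has zero derivative at $z_*$, so its contribution to the difference of the colliding sheets is small relative to $|x-x_*|^{3/2}$.

It remains to treat the finitely many rays in $|u|\ge\rho$, where we need only $1\prec l$. By continuity, the inequalities hold on these rays up to some radius $\rho'>\rho$. Fix $\rho<\rho_1<\rho'$ and set
$$S=\hat S-v^n(v+q)^2\,(u/\rho_1)^{d-n-2}.$$
Here $d$ is large and such that $u^d>0$ on all the rays.

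The added term is negligible on $|u|\le\rho$. On the rays beyond $\rho$, its real part is negative and comparable to its modulus, and beyond $\rho'$ it dominates all other terms. It also keeps the vanishing conditions at $z=0$ and $z_*$.

Thus $S-S_0$ is a polynomial in $u$ of degree $d$, and the tiling is valid for $S$. Properties (i), (ii) and (iii) hold by construction. $\square$
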